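\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\newcommand{\R}{\mathbb R}
\newcommand{\delo}{\partial\Omega}
\newcommand{\W}{\mathcal W}
\newcommand{\Lip}{\mathrm{Lip}_c}
\renewcommand{\div}{\operatorname{div}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}[section]

\begin{document}

\title{A necessary and sufficient condition on the coefficients for the $A_\infty$ property of elliptic measure}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We characterize the real, bounded measurable matrices $A$ for which the elliptic measure of $\div A\nabla$ is an $A_\infty$ weight. This happens exactly when some function comparable to the distance to the boundary solves the adjoint equation up to a Carleson measure error. It also happens exactly when $A$ is a scalar Carleson perturbation of a matrix with constant Poisson kernel. The second statement is a converse to the perturbation theorem of Fefferman, Kenig and Pipher. As a consequence we parametrize all these matrices, by an explicit formula in the half-plane.
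\end{abstract}

\section{Introduction}

This paper describes all the operators $L=-\div A\nabla$ whose elliptic measure is in $A_\infty$ with respect to surface measure. The matrix $A$ is real, bounded, measurable and uniformly elliptic, and it need not be symmetric. The domain may be a half-space, the region above a Lipschitz graph, or any uniform domain with unbounded Ahlfors regular boundary.

The $A_\infty$ property has several characterizations in terms of \emph{solutions}. Classically, it is equivalent to solvability of the $L^p$ Dirichlet problem for large $p$. Dindo\v s, Kenig and Pipher \cite{DKP} proved that it is equivalent to solvability of the $BMO$ Dirichlet problem. In \cite{KKiPT} a Carleson measure estimate for bounded solutions was shown to be enough, and both results extend to uniform domains \cite{Z,CHMT}. These theorems do not say which matrices have the property, and some matrices do not have it \cite{CFK,MM}.

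For the \emph{coefficients} there are three main families of sufficient conditions. The matrix may be independent of a transversal variable \cite{JK,KKoPT,HKMP}. Its gradient, or only the gradient of its last row, may satisfy a Carleson condition \cite{KP,DFM1}. Or it may be a Carleson perturbation of a matrix that already has the property \cite{D,FKP}.

None of these is an intrinsic description. The sharpness results in \cite{FJK,FKP} show that a weaker hypothesis of the same kind admits some bad example, but they give no information about a given good operator. The naive converse of the perturbation theorem is false, because a change of variables that fixes the boundary alters the coefficients and preserves the measure. This is how \cite{LYYYZ} answered Problem 3.2.23 of Kenig \cite{K} in the negative. That problem asked whether a Carleson perturbation of the Laplacian whose Poisson kernel has logarithm in $VMO$ must satisfy the vanishing Carleson condition.

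We prove that the converse becomes true when the Laplacian is replaced by the class of all operators with constant Poisson kernel. Every matrix with the $A_\infty$ property is a Carleson perturbation of a matrix in this class, and the perturbation can be taken to be multiplication by a scalar function. The same holds in the vanishing case. This yields a criterion of $Tb$ type, which is linear and involves one auxiliary function: $A_\infty$ holds if and only if there is a $\rho$, comparable to the distance to the boundary, such that $L^*\rho$ is the divergence of a field satisfying a Carleson condition.

The sufficiency of such conditions is familiar in special cases. Integration by parts against a suitable substitute for the distance is the method of \cite{KP,HKMP,DFM1}. Closest to us is Feneuil \cite{F}, who exhibits matrices whose Green function is comparable to the distance and then perturbs them. Scalar multiplicative perturbations are studied in \cite{FP}, and Carleson estimates for the ratio of the Green function to a distance in \cite{DLM,BTZ,FLM}. The main new point here is necessity, with no assumption on $A$. We know of a precedent only in the plane, where quasiconformal extensions realize $A_\infty$ weights by Carleson perturbations of the Laplacian \cite{FKP,AZ}. A scalar coefficient whose Green function is comparable to the distance was constructed for a planar Cantor set in \cite{DM}.

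The proof of necessity solves two weighted Neumann problems with surface measure as data. In the first, the weight is a high power of the Green function, which is in the spirit of the Doob transform (compare \cite{GS}). Its solution gives $\rho$. In the second, the weight is $\rho^2$, and the solution gives the scalar factor. Besides the De Giorgi--Nash--Moser theory we use only the basic properties of elliptic measure, recalled in the next section.

\section{Definitions and Statements of Main Theorems}

Let $\Omega\subset\R^{n+1}$, $n\ge1$, be a domain. We write $\delta(X)=\operatorname{dist}(X,\delo)$ and $\sigma=\mathcal H^n|_{\delo}$. A surface ball is a set $\Delta=\Delta(x,r)=B(x,r)\cap\delo$ with $x\in\delo$, and $T(\Delta)=B(x,r)\cap\Omega$. The space of compactly supported Lipschitz functions on $\R^{n+1}$ is denoted by $\Lip$.

Throughout, $\Omega$ is a uniform domain with unbounded Ahlfors regular boundary. This means:
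\begin{itemize}
\item $\sigma(\Delta(x,r))\approx r^n$ for all $x\in\delo$ and $r>0$;
\item each $T(\Delta)$ contains a corkscrew point $X_\Delta$, with $\delta(X_\Delta)\approx r$;
\item $\Omega$ satisfies the Harnack chain condition.
\end{itemize}
No rectifiability is assumed. We take $\delo$ unbounded in order to have a canonical pole, and we do not treat bounded domains.

A real measurable matrix $A$ is \emph{elliptic} if $A\xi\cdot\xi\ge\lambda|\xi|^2$ and $|A|\le\lambda^{-1}$ for some $\lambda>0$. Unless we say otherwise, implicit constants depend only on $n$, $\lambda$ and the constants of $\Omega$.

We use the following facts; see \cite{DFM2}, and \cite[Section 3]{DaFM} for the pole at infinity. Up to a constant factor there is exactly one positive solution $G$ of $\div A^T\nabla G=0$ in $\Omega$ that vanishes on $\delo$. The elliptic measure of $L$ with pole at infinity is the measure $\omega=\omega_A$ given by
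\begin{equation}\label{flux}
\int_{\delo}\varphi\,d\omega=-\int_\Omega A^T\nabla G\cdot\nabla\varphi\,dX,\qquad\varphi\in\Lip .
\end{equation}
It is doubling, and on each $\Delta$ the measure $\omega/\omega(\Delta)$ is comparable to elliptic measure with pole at $X_\Delta$. Put $k_\Delta=\omega(\Delta)/\sigma(\Delta)$. There is an $\alpha\in(0,1)$ such that, for $\Delta$ of radius $r$,
\begin{equation}\label{cfms}
G(X_\Delta)\approx r\,k_\Delta,\qquad G(Y)\lesssim\Big(\frac{\delta(Y)}r\Big)^\alpha G(X_\Delta)\quad\text{for }Y\in T(\Delta).
\end{equation}

\begin{definition}
We write $\omega\in A_\infty$ if $d\omega=k\,d\sigma$ and
\[
[\omega]=\sup_\Delta\ k_\Delta\exp\Big(-\fint_\Delta\log k\,d\sigma\Big)<\infty .
\]
\end{definition}

This is one of the usual equivalent definitions. In particular, it holds if and only if for each $\varepsilon>0$ there is a $c>0$ such that $\omega(S)\ge c\,\omega(\Delta)$ whenever $S\subset\Delta$ and $\sigma(S)\ge\varepsilon\sigma(\Delta)$ (see \cite{CF}; both measures are doubling).

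\begin{definition}
The Carleson norm of a function or vector field $F$ on $\Omega$ is given by
\[
\|F\|_{\mathcal C}^2=\sup_\Delta\frac1{\sigma(\Delta)}\int_{T(\Delta)}|F|^2\,\frac{dX}{\delta}.
\]
A \emph{Carleson multiplier} is a continuous function $a$ on $\Omega$, bounded above and below by positive constants, such that $\|a^\sharp\|_{\mathcal C}<\infty$. Here $a^\sharp(X)=\sup_{B(X,\delta(X)/2)}|a-1|$.
\end{definition}

Thus $aA_0$ is a perturbation of $A_0$ in exactly the sense of \cite{FKP}.

\begin{definition}
An elliptic matrix $A_0$ is \emph{flat} if $\omega_{A_0}$ is a constant multiple of $\sigma$.
\end{definition}

Our main result is the following.

\begin{theorem}\label{main}
For every elliptic matrix $A$ on $\Omega$ the following are equivalent.
\begin{itemize}
\item[(i)] $\omega_A\in A_\infty$.
\item[(ii)] There are a function $\rho\in W^{1,2}_{loc}(\Omega)$ comparable to $\delta$ and a vector field $F$ with $\|F\|_{\mathcal C}<\infty$ such that
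\[
\div\,(A^T\nabla\rho+F)=0\quad\text{in }\Omega .
\]
\item[(iii)] $A=aA_0$, where $A_0$ is flat and $a$ is a Carleson multiplier.
\end{itemize}
If (i) holds, one can take $\rho\approx\delta$ and $a\approx1$ with constants independent of $[\omega_A]$, and
\[
\|F\|_{\mathcal C}^2+\|a^\sharp\|_{\mathcal C}^2\lesssim1+\log[\omega_A].
\]
Conversely, (ii) gives $\log[\omega_A]\le C(1+\|F\|^2_{\mathcal C})$, and (iii) gives $\log[\omega_A]\le C(1+\|a^\sharp\|^2_{\mathcal C})$. Here $C$ depends also on the upper and lower bounds for $\rho/\delta$ or $a$.
\end{theorem}

So, up to an additive constant, $\log[\omega_A]$ is comparable to the squared Carleson distance from $A$ to the flat matrices.

\medskip
\noindent{\bf Remark 2.1.} Condition (ii) can be verified without solving an equation. In $\R^{n+1}_+$, let $(b,d)$ be the last row of $A$, and let $\beta=b/d$. Take
\[
\rho=t/d,\qquad F=(t\,\partial_t\beta,\,-t\div_x\beta)-t\,A^T\nabla(1/d).
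\]
Then $A^T\nabla\rho+F=(\partial_t(t\beta),\,1-t\div_x\beta)$ is divergence free. So (ii) holds when $\|t\nabla b\|_{\mathcal C}+\|t\nabla d\|_{\mathcal C}<\infty$, as in \cite{KP,DFM1}.

If $(\rho,F)$ serves for $A$, then $(\rho,F+(A-A')^T\nabla\rho)$ serves for any $A'$ with $\|(A-A')^T\nabla\rho\|_{\mathcal C}<\infty$. This contains the theorem of \cite{FKP}, and shows that it is enough to control the perturbation on the single vector field $\nabla\rho$.

We do not reprove \cite{HKMP}. Combined with Theorem \ref{main}, it shows that every real $t$-independent matrix is also a Carleson multiple of a flat one.

\medskip
The next theorem is a corrected form of the converse proposed in \cite[Problem 3.2.23]{K}. We say that $\log k\in VMO$ if its mean oscillation on $\Delta(x,r)$ tends to $0$ as $r\to0$, uniformly in $x$.

\begin{theorem}\label{vmo}
If $\omega_A\in A_\infty$ and $\log k\in VMO$, then the multiplier in (iii) can be chosen so that
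\[
\lim_{r\to0}\ \sup_{x\in\delo}\ r^{-n}\int_{T(\Delta(x,r))}(a^\sharp)^2\,\frac{dX}\delta=0 .
\]
\end{theorem}

The opposite implication, in Lipschitz and chord-arc domains, is the subject of \cite{E,MPT}.

It remains to describe the flat matrices. We shall see that for each elliptic matrix $E$ there is a unique $U_E\in W^{1,2}_{loc}(\Omega)$, comparable to $1/\delta$, such that
\begin{equation}\label{UE}
\int_\Omega\delta^2E^T\nabla U_E\cdot\nabla\varphi\,dX=\int_{\delo}\varphi\,d\sigma,\qquad\varphi\in\Lip .
\end{equation}

\begin{theorem}\label{param}
The elliptic matrices with $\omega_A\in A_\infty$ are exactly the matrices
\[
A=a\,(\delta U_E)^2E,
\]
where $E$ is an arbitrary elliptic matrix and $a$ is an arbitrary Carleson multiplier. Any two of them are joined by a Lipschitz path in $L^\infty$ along which the ellipticity constants and $[\omega]$ stay bounded.
\end{theorem}

In the half-plane the description involves no boundary value problem at all.

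\begin{theorem}\label{plane}
Let $\Omega=\R^2_+$. The elliptic matrices with $\omega_A\in A_\infty$ are exactly the matrices
\[
A=a\,(\det Df)\,(Df)^{-1}\begin{pmatrix}p&q\\0&1\end{pmatrix}(Df)^{-T}.
\]
Here $a$ is a Carleson multiplier, $f$ is a quasiconformal self-map of $\R^2_+$ that equals the identity on the boundary, and $p,q$ are bounded measurable functions with $\operatorname{ess\,inf}(p-q^2/4)>0$.
\end{theorem}

\section{Proofs}

Let $\W$ be a Whitney decomposition of $\Omega$ into dyadic cubes $W$, with center $X_W$ and side $\ell(W)$, such that $\delta\approx\ell(W)$ on $8W$. Let $\Delta_W$ be a surface ball of radius $\ell(W)$ centered at a boundary point nearest to $W$. Put $k_W=k_{\Delta_W}$ and $[H]_W=(\fint_W|H|^2)^{1/2}$. By \eqref{cfms} and the inequalities of Harnack and Caccioppoli,
\begin{equation}\label{GW}
G\approx\ell(W)k_W\ \text{ on }4W,\qquad[\nabla\log G]_W\lesssim\ell(W)^{-1}.
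\end{equation}

When a ball $\Delta=\Delta(x,r)$ has been fixed, we normalize $G$ so that $k_\Delta=1$. We then write $\W_s$ for the cubes of side $s$ that meet $B(x,2r)$. For these cubes $s\lesssim r$, and the balls $\Delta_W$ lie in $C\Delta$ and have bounded overlap. By doubling,
\begin{equation}\label{count}
\sum_{W\in\W_s}s^n(1+k_W)\lesssim r^n,\qquad|\log k_W|\lesssim1+\log^+(r/s)\quad(W\in\W_s).
\end{equation}

Both directions of Theorem \ref{main} use one identity. Suppose that $\rho\in W^{1,2}_{loc}(\Omega)$ is comparable to $\delta$, that $F\in L^2_{loc}(\Omega)$, and that $J=A^T\nabla\rho+F$ is divergence free. Set
\[
v=\log(G/\rho),\qquad D=\rho A^T\nabla v-F=e^{-v}A^T\nabla G-J .
\]
By \eqref{GW}, $v=\log k_W+O(1)$ on $W$. Let $\zeta\in W^{1,2}\cap L^\infty$ have compact support in $\Omega$. Test $\div J=0$ with $\zeta(v-1)$, test $\div A^T\nabla G=0$ with $\zeta e^{-v}$, and add. The result is
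\begin{equation}\label{id}
\int\zeta\,D\cdot\nabla v=\int(vJ+D)\cdot\nabla\zeta .
\end{equation}

We always take $\zeta=\chi\,\eta(\rho/\tau)$, where $\tau>0$ is small and $\eta(s)=\min(1,(s-1)_+)$. The cutoff $0\le\chi\le1$ equals $1$ on $B(x,3r/2)$, is supported in $B(x,2r)$, and has $|\nabla\chi|\lesssim1/r$. With $\Sigma_\tau=\{\tau<\rho<2\tau\}\cap B(x,2r)$,
\[
\nabla\zeta=\eta(\rho/\tau)\nabla\chi+\tau^{-1}\chi\,1_{\Sigma_\tau}\nabla\rho .
\]

\medskip
\noindent{\it Proof of Theorem \ref{main}: (iii) implies (ii).} Let $\rho$ be the Green function at infinity of $A_0$, normalized so that $\omega_{A_0}=\sigma$. Then $\rho\approx\delta$ and $[\nabla\rho]_W\lesssim1$. The field $F=(1-a)A_0^T\nabla\rho$ satisfies $A^T\nabla\rho+F=A_0^T\nabla\rho$ and $\|F\|_{\mathcal C}\lesssim\|a^\sharp\|_{\mathcal C}$.

\medskip
\noindent{\it (ii) implies (i).} Let $M=1+\|F\|^2_{\mathcal C}$ and fix $\Delta$. We have $[F]_{2W}^2\lesssim M$. So Caccioppoli's inequality and \eqref{GW} give
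\[
[\nabla\rho]_W+[J]_W+[D]_W\lesssim M^{1/2}.
\]

We estimate the terms of \eqref{id}. By ellipticity $D\cdot\nabla v\ge-C|F|^2/\delta$, so the left side is at least $-CMr^n$. By \eqref{count}, summing over dyadic $s\lesssim r$,
\[
\int|vJ+D|\,|\nabla\chi|\lesssim Mr^n\sum_s\frac sr\Big(1+\log^+\frac rs\Big)\lesssim Mr^n .
\]
The set $\Sigma_\tau$ meets only cubes of side comparable to $\tau$, and $v^+\le e^v\lesssim k_W$ on $W$. Hence
\[
\frac1\tau\int_{\Sigma_\tau}(|D|+v^+|J|)\,|\nabla\rho|\lesssim M\sum_{s\approx\tau}\sum_{W\in\W_s}s^n(1+k_W)\lesssim Mr^n .
\]
The only term left is the one containing $v^-$, and \eqref{id} shows that
\[
\frac1\tau\int_{\Sigma_\tau}\chi\,v^-\,J\cdot\nabla\rho\le CMr^n .
\]
Since $J\cdot\nabla\rho\ge\frac\lambda2|\nabla\rho|^2-C|F|^2$, we obtain
\begin{equation}\label{layer}
\frac1\tau\int_{\Sigma_\tau}\chi\,v^-|\nabla\rho|^2\lesssim Mr^n+\log\frac r\tau\int_{\Sigma_\tau}\frac{|F|^2}\delta .
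\end{equation}
The sets $\Sigma_{2^{-j}}$ are disjoint, so the integrals of $|F|^2/\delta$ over them have a finite sum. As $\sum1/j=\infty$, the last term of \eqref{layer} tends to $0$ along some sequence $\tau\to0$.

Let $y\in\Delta$. By the corkscrew condition, $B(y,C\tau)$ contains a Whitney cube on which $\rho\le\tau$ and another on which $\rho\ge2\tau$, both of side comparable to $\tau$. Poincar\'e's inequality for $\eta(\rho/\tau)$ along a Harnack chain joining them gives
\[
\int_{\Sigma_\tau\cap B(y,C\tau)}|\nabla\rho|^2\gtrsim\tau^{n+1}.
\]
On the domain of integration, $v=\log k_{\Delta(y,\tau)}+O(1)$. Integrating in $y$ and using Fubini's theorem, we get
\[
\int_\Delta\log^-k_{\Delta(y,\tau)}\,d\sigma(y)\lesssim r^n+\frac1\tau\int_{\Sigma_\tau}\chi\,v^-|\nabla\rho|^2 .
\]

Let $k$ be the density of the absolutely continuous part of $\omega$. Then $k_{\Delta(y,\tau)}\to k(y)$ for $\sigma$-a.e.\ $y$. Fatou's lemma and \eqref{layer} yield, for every $\Delta$,
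\[
\fint_\Delta\log^-(k/k_\Delta)\,d\sigma\le CM .
\]
If $S\subset\Delta$ and $\sigma(S)\ge\varepsilon\sigma(\Delta)$, then $k\ge e^{-2CM/\varepsilon}k_\Delta$ on at least half of $S$. Thus $\omega(S)\ge\frac\varepsilon2e^{-2CM/\varepsilon}\omega(\Delta)$. So $\omega\in A_\infty$, and the last display gives $\log[\omega]\le CM$.

\bigskip
\noindent{\it Proof of the Converse.} We show that (i) implies (ii) and (iii). This rests on two lemmas about weighted Neumann problems, which are proved afterwards.

Call a positive continuous function $\Theta$ on $\Omega$ an \emph{admissible weight} if it is comparable to a constant on each $4W$ and
\begin{equation}\label{adm}
\Theta(Y)\lesssim(\delta(Y)/r)^2\,\Theta(X_\Delta)\qquad\text{for }Y\in T(\Delta),\ \Delta=\Delta(x,r).
\end{equation}
The weight $\delta^2$ is admissible. By \eqref{cfms}, so is $G^\gamma$ with $\gamma=2/\alpha$.

\begin{lemma}\label{pot}
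Let $\Theta$ be admissible and $E$ elliptic. There is a $U\in W^{1,2}_{loc}(\Omega)$ such that $U\approx\delta/\Theta$, $[\Theta\nabla U]_W\lesssim1$ for all $W$, and
\[
\int_\Omega\Theta E^T\nabla U\cdot\nabla\varphi=\int_{\delo}\varphi\,d\sigma,\qquad\varphi\in\Lip .
\]
\end{lemma}

We say that a vector field $H$ has \emph{size} $h$ on $W$ if
\[
\Big(\fint_{B(Y,s)}|H|^2\Big)^{1/2}\le h\,\Big(\frac{\ell(W)}s\Big)^{1-\theta}\qquad\text{for }Y\in W,\ 0<s\le\ell(W)/2 .
\]
Here $\theta>0$ is an interior H\"older exponent for the equations at hand. If $u$ solves a uniformly elliptic equation in $4W$, the estimates of De Giorgi--Nash and Caccioppoli give
\begin{equation}\label{dg}
\sup_{2W}|u|\lesssim\fint_{4W}|u|,\qquad\nabla u\text{ has size }\frac C{\ell(W)}\fint_{4W}|u|\text{ on }W .
\end{equation}

\begin{lemma}\label{stab}
Let $E$ be elliptic and $Z\in W^{1,2}_{loc}(\Omega)$, with $\delta|Z|$ and $[\delta^2\nabla Z]_W$ bounded. Let $H$ have size $h_W$ on each $W$, with $\sup h_W<\infty$. Suppose that
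\[
\int_\Omega\delta^2E^T\nabla Z\cdot\nabla\varphi=\int_\Omega H\cdot\nabla\varphi,\qquad\varphi\in\Lip .
\]
Then $\sup_W\delta|Z|\lesssim\sum_{W'}K(W,W')\,h_{W'}$, where, for some $\kappa>0$,
\[
K(W,W')=\frac{\ell(W)\,\ell(W')^{n+\kappa}}{(\ell(W)+\ell(W')+|X_W-X_{W'}|)^{n+1+\kappa}} .
\]
\end{lemma}

Consider the cubes of side $s\le R$ within distance $R$ of a given point. By Ahlfors regularity there are at most $C(R/s)^n$ of them. Grouping the cubes by the dyadic size of the denominator, we find
\begin{equation}\label{schur}
\sum_{W'}K(W,W')\lesssim1,\qquad\sum_W\ell(W)^nK(W,W')\lesssim\ell(W')^n .
\end{equation}

The two lemmas with $\Theta=\delta^2$ and $H=0$ give the existence and uniqueness of $U_E$ in \eqref{UE}. Moreover,
\begin{equation}\label{Pi}
\Pi(E):=(\delta U_E)^2E\quad\text{is flat.}
\end{equation}
Indeed, $\Pi(E)$ is elliptic, and $w=1/U_E\approx\delta$ satisfies $-\Pi(E)^T\nabla w=\delta^2E^T\nabla U_E$. So $w$ is the Green function at infinity of $\Pi(E)$, and \eqref{flux} holds with $\omega=\sigma$.

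\medskip
\noindent{\it Step 1: the function $\rho$.} Let $U_0$ be given by Lemma \ref{pot} with $\Theta=G^\gamma$ and $E=A$. Define
\[
\rho=(\gamma-1)G^\gamma U_0,\qquad J=-G^\gamma A^T\nabla U_0,\qquad F=J-A^T\nabla\rho .
\]
These are unchanged when $G$ is multiplied by a constant $c$ and $U_0$ by $c^{-\gamma}$. We have $\rho\approx\delta$ and $[J]_W+[\nabla\rho]_W+[F]_W\lesssim1$. Also
\begin{equation}\label{unit}
-\int_\Omega J\cdot\nabla\varphi=\int_{\delo}\varphi\,d\sigma,\qquad\varphi\in\Lip,
\end{equation}
so $J$ is divergence free. Since $(\gamma-1)U_0=\rho G^{-\gamma}$ and $\nabla\log G=\nabla\log\rho+\nabla v$,
\[
F=\frac\gamma{\gamma-1}\,\rho A^T\nabla v,\qquad D=-\frac F\gamma,\qquad-D\cdot\nabla v\approx\frac{|F|^2}\delta .
\]

\medskip
\noindent{\it Step 2: the Carleson estimate for $F$.} Fix $\Delta$ and use \eqref{id}. We have $[\nabla\zeta]_W\lesssim1/r$ for all cubes except those of side comparable to $\tau$, where $[\nabla\zeta]_W\lesssim1/\tau$. Apply the Cauchy--Schwarz inequality on each cube and let $\tau\to0$. This gives
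\[
\int_{T(\Delta)}\frac{|F|^2}\delta\lesssim\sup_s\sum_{W\in\W_s}s^n\Big(\sup_W|v|+[F]_W\Big).
\]
Put $\varepsilon_W=\sup_W|v-\log k_W|+[F]_W$, so that $\varepsilon_W\lesssim1$. By (i), $d\omega=k\,d\sigma$, and Jensen's inequality gives $|\log k_W|\le\fint_{\Delta_W}(|\log k|+|k-1|)\,d\sigma$. Therefore
\begin{equation}\label{carl}
\int_{T(\Delta)}\frac{|F|^2}\delta\lesssim\int_{C\Delta}(|\log k|+|k-1|)\,d\sigma+r^n\sup_{\ell(W)\le Cr}\varepsilon_W .
\end{equation}
Now $|\log k|\le2k-\log k$ and $k_{C\Delta}\approx k_\Delta=1$. Hence $\|F\|^2_{\mathcal C}\lesssim1+\log[\omega]$, and (ii) is proved.

\medskip
\noindent{\it Step 3: the size of $F$.} Let $m=\rho/G=e^{-v}$, so that $|F|\approx G|\nabla m|$. Both $mG^{1-\gamma}=(\gamma-1)U_0$ and $G^{1-\gamma}$ solve $\div G^\gamma A^T\nabla u=0$. After division by a constant, this equation is uniformly elliptic in $4W$. So \eqref{dg} applies to $u=(m-c)G^{1-\gamma}$ for any constant $c$. We have
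\[
G\nabla m=G^\gamma\nabla u+(\gamma-1)G^\gamma u\,\nabla\log G,
\]
and $\nabla\log G$ has size $C/\ell(W)$ on $W$. It follows that
\begin{equation}\label{osc}
\sup_W|m-c|\lesssim\fint_{4W}|m-c|,\qquad F\text{ has size }Ck_W\fint_{4W}|m-c|\text{ on }W .
\end{equation}
Take for $c$ the mean of $m$ on $4W$. By Poincar\'e's inequality, $F$ has size $h_W=C[F]_{4W}\lesssim1$ on $W$.

\medskip
\noindent{\it Step 4: the factorization.} Let $E=(\rho/\delta)^2A$ and $U=U_E$. Define
\[
A_0=\Pi(E)=(\rho U)^2A,\qquad a=(\rho U)^{-2}.
\]
Then $A=aA_0$, the matrix $A_0$ is flat, and $a\approx1$ is continuous. It remains to estimate $a-1$.

The function $Z=U-1/\rho$ satisfies $\delta^2E^T\nabla Z=\delta^2E^T\nabla U+A^T\nabla\rho$. By \eqref{UE} and \eqref{unit},
\[
\int_\Omega\delta^2E^T\nabla Z\cdot\nabla\varphi=\int_\Omega(A^T\nabla\rho-J)\cdot\nabla\varphi=-\int_\Omega F\cdot\nabla\varphi,\qquad\varphi\in\Lip .
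\]
Since $|a-1|\approx|\rho U-1|\approx\delta|Z|$, Lemma \ref{stab} gives
\[
\sup_W|a-1|\lesssim\sum_{W'}K(W,W')\,h_{W'} .
\]

Fix $\Delta$ of radius $r$ and a large number $\Lambda$. By \eqref{schur} and Schur's test, $K$ is bounded on $\ell^2$ with weights $\ell(W)^n$. We use this for the cubes $W'$ that meet $T(\Lambda\Delta)$. For $W\subset T(C\Delta)$, the other cubes contribute at most $C\ell(W)/(\Lambda r)$ to the sum. Consequently
\begin{equation}\label{asharp}
\int_{T(\Delta)}\frac{(a^\sharp)^2}\delta\lesssim\int_{T(C\Lambda\Delta)}\frac{|F|^2}\delta+\Lambda^{-2}r^n .
\end{equation}
With $\Lambda$ fixed, Step 2 gives $\|a^\sharp\|^2_{\mathcal C}\lesssim1+\log[\omega]$. This proves (iii), assuming the two lemmas.

\bigskip
\noindent{\it Proof of Lemma \ref{pot}.} Let $d\nu=\Theta\,dX$ on $\Omega$. By \eqref{adm}, $\nu(T(\Delta))\approx r^{n+1}\Theta(X_\Delta)$, and so $\nu$ is doubling on $\overline\Omega$. It also supports a Poincar\'e inequality:
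\[
\int_{T(\Delta)}|u-u_{W_0}|\,d\nu\lesssim r\int_{T(C\Delta)}|\nabla u|\,d\nu .
\]
Here $u_{W_0}$ is the mean of $u$ on the cube $W_0$ containing $X_\Delta$. To see this, join each cube that meets $T(\Delta)$ to $W_0$ by a Harnack chain of geometrically growing cubes. A cube $W'$ occurs only in chains that start in $B(X_{W'},C\ell(W'))$, and this ball has $\nu$-measure at most $C\nu(W')$. Summing the local Poincar\'e inequalities gives the claim.

Doubling and the Poincar\'e inequality give the Sobolev inequality \cite{HK}. They are all that the De Giorgi--Moser method requires, and symmetry of $E$ plays no role (see \cite{GS,KS}). Thus local boundedness, the weak Harnack inequality and H\"older continuity hold up to $\delo$, in scale invariant form. They hold for solutions of $-\div\Theta E\nabla u=\Theta g$, with $g$ bounded, under the natural boundary condition, that is, with test functions that need not vanish on $\delo$.

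Fix $W$ and write $\ell=\ell(W)$. For $R\ge\ell$ put $c(R)=R^2/\nu(B(X_W,R))$. By \eqref{adm},
\begin{equation}\label{cR}
\ell^nc(\ell)\approx\ell/\Theta(X_W),\qquad(2^jR)^nc(2^jR)\lesssim2^{-j}R^nc(R).
\end{equation}
Let $\mathcal H$ be the completion of $\Lip$ in the norm $\|u\|=\|\nabla u\|_{L^2(\nu)}$. Summing the Poincar\'e inequality over the balls $B(X_W,2^jR)$ gives
\begin{equation}\label{hardy}
\fint_{B(X_W,R)}u^2\,d\nu\lesssim c(R)\,\|u\|^2,\qquad u\in\mathcal H .
\end{equation}
Given a function $0\le f\le1$ on $W$, the Lax--Milgram theorem provides $V=V_{W,f}\in\mathcal H$ with
\[
\int_\Omega\Theta E\nabla V\cdot\nabla\varphi=\fint_Wf\varphi,\qquad\varphi\in\mathcal H .
\]
Testing with $V^-$, $V$ and $\min(V,s)$ shows that $V\ge0$, $\|V\|^2\lesssim c(\ell)$ and $\|\min(V,s)\|^2\lesssim s$.

We claim that, for $Y,Y'\in\overline\Omega$ with $R=\ell+|Y-X_W|$ and $|Y-Y'|\le R/2$,
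\begin{equation}\label{V}
V(Y)\lesssim c(R),\qquad|V(Y)-V(Y')|\lesssim\Big(\frac{|Y-Y'|}R\Big)^\kappa c(R).
\end{equation}
If $R\lesssim\ell$, the first bound follows from \eqref{hardy} and local boundedness. Otherwise Harnack's inequality gives $V\ge s:=V(Y)/C$ on $\Omega\cap B(Y,R/C)$. Then \eqref{hardy}, applied to $\min(V,s)$, gives $s^2\lesssim c(R)s$. The second bound follows from the first by the H\"older estimate.

When $f=1$ there is also a lower bound. Testing with a bump function equal to $1$ on $W$ shows that $\|V\|^2\gtrsim c(\ell)$, and so $\fint_WV\gtrsim c(\ell)$. By \eqref{V} and the weak Harnack inequality, $V\gtrsim c(\ell)$ on $\Delta_W$. Together with \eqref{cR} and \eqref{V}, this gives
\begin{equation}\label{Vsigma}
\int_{\delo}V_{W,1}\,d\sigma\approx\ell/\Theta(X_W).
\end{equation}

We now approximate $\sigma$. Partition $\delo\cap B(0,j)$ into pieces by means of a maximal $2^{-j}$-separated set, and spread the mass of each piece uniformly over a nearby corkscrew ball of radius comparable to $2^{-j}$. The resulting measures $\sigma_j$ have compact support in $\Omega$ and density at most $C/\delta$. They satisfy $\sigma_j(B(Y,R))\lesssim R^n$ for all balls, and they converge weakly to $\sigma$.

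Let $U_j\in\mathcal H$ solve $\int\Theta E^T\nabla U_j\cdot\nabla\varphi=\int\varphi\,d\sigma_j$ for $\varphi\in\mathcal H$. Then $U_j\ge0$, and by \eqref{V} and \eqref{cR},
\[
\fint_WfU_j=\int V_{W,f}\,d\sigma_j\lesssim\ell/\Theta(X_W).
\]
Interior estimates give $U_j\lesssim\delta/\Theta$ and $[\Theta\nabla U_j]_W\lesssim1$, uniformly in $j$ and $W$. So a subsequence converges weakly in $W^{1,2}_{loc}(\Omega)$ to some $U$, and $\Theta\nabla U_j\to\Theta\nabla U$ weakly in $L^2(\Omega\cap B)$ for every ball $B$. The limit satisfies the required equation. By \eqref{V} and \eqref{cR} it also satisfies
\begin{equation}\label{repU}
\fint_WfU=\int_{\delo}V_{W,f}\,d\sigma .
\end{equation}
Harnack's inequality and \eqref{Vsigma} now give $U\approx\delta/\Theta$.\qed

\medskip
\noindent{\it Proof of Lemma \ref{stab}.} Take $V=V_{W,f}$ as above, with $\Theta=\delta^2$. Then $c(R)\approx R^{-n-1}$. By \eqref{V} and Caccioppoli's inequality,
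\begin{equation}\label{gradV}
[\nabla V]_{W'}\lesssim\ell(W')^{\kappa-1}R^{-n-1-\kappa},\qquad R=\ell(W)+|X_W-X_{W'}| .
\end{equation}
We first show that
\begin{equation}\label{repZ}
\fint_WfZ=\int_\Omega H\cdot\nabla V .
\end{equation}
Let $\psi\in\Lip$ equal $1$ on $B(X_W,N)$ and vanish outside $B(X_W,2N)$, with $|\nabla\psi|\lesssim1/N$ and $N$ large. Let $\eta_\tau=\eta(\delta/\tau)$. On the support of $\psi$, the set $\{\delta<2\tau\}$ has volume $O(\tau)$.

Test the equation for $V$ with $\psi\eta_\tau Z$. By \eqref{gradV}, the term containing $\nabla\eta_\tau$ is $O(\tau^\kappa)$. Letting $\tau\to0$, we get
\[
\fint_WfZ=\int\psi\,\delta^2E^T\nabla Z\cdot\nabla V+\int Z\,\delta^2E\nabla V\cdot\nabla\psi .
\]

Next let $Q=\delta^2E^T\nabla Z-H$, so that $[Q]_{W'}$ is bounded. Extend $\phi=\psi V$ to a compactly supported $\kappa$-H\"older function on $\R^{n+1}$, and let $\phi_\tau$ be its mollification at scale $\tau$. The function $\phi_\tau+\eta_\tau(\phi-\phi_\tau)$ is a legitimate test function for $Q$. It differs from $\phi$ by $(1-\eta_\tau)(\phi-\phi_\tau)$. We have $|\phi-\phi_\tau|+\tau|\nabla\phi_\tau|=O(\tau^\kappa)$. With \eqref{gradV}, this shows that the integral of $Q$ against the gradient of the difference is $O(\tau^\kappa)$. Hence $\int Q\cdot\nabla(\psi V)=0$, and
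\[
\fint_WfZ=\int\psi\,H\cdot\nabla V+\int(Z\,\delta^2E\nabla V-VQ)\cdot\nabla\psi .
\]
The last integral is $O(1/N)$, which proves \eqref{repZ}.

Take for $f$ the indicator functions of $\{Z>0\}$ and $\{Z<0\}$. Then \eqref{repZ} and \eqref{gradV} give
\[
\ell(W)\fint_W|Z|\lesssim\sum_{W'}K(W,W')\,h_{W'} .
\]
Finally, $Z$ solves $\div\delta^2E^T\nabla Z=\div H$ in $2W$, and $H$ satisfies a Morrey bound there. Morrey's interior estimate \cite[Chapter 5]{M} gives
\[
\sup_W\delta|Z|\lesssim\ell(W)\fint_{2W}|Z|+\max_{W'\cap2W\ne\emptyset}h_{W'} .
\]
If $W'$ meets $2W$, then $K(W,W')\approx1$ and $K(W',\cdot)\approx K(W,\cdot)$. The lemma follows, and the proof of Theorem \ref{main} is complete.\qed

\bigskip
\noindent{\it Proof of Theorem \ref{vmo}.} We use the multiplier constructed above. By the John--Nirenberg inequality, as the radius of $\Delta$ tends to $0$,
\begin{equation}\label{jn}
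\fint_\Delta\big(|\log(k/k_\Delta)|+|k/k_\Delta-1|\big)\,d\sigma\to0\quad\text{uniformly.}
\end{equation}
It suffices to show that $\varepsilon_W\to0$ uniformly as $\ell(W)\to0$. For then the right side of \eqref{carl} is $o(r^n)$, and we may let $r\to0$ and afterwards $\Lambda\to\infty$ in \eqref{asharp}.

Let $V=V_{W,f}$, with $\Theta=G^\gamma$ and $E=A$. The function $Z=G^{1-\gamma}/(\gamma-1)$ satisfies $\Theta A^T\nabla Z=-A^T\nabla G$. So \eqref{flux} and the two integrations by parts that proved \eqref{repZ} give
\[
\fint_WfZ=\int_{\delo}V\,d\omega .
\]
Indeed, by \eqref{GW} and \eqref{count} the errors near the boundary are again $O(\tau^\kappa)$. The errors containing $\nabla\psi$ are $O(G(X_{\Delta'})^{1-\gamma})$, where $\Delta'$ has radius $N$ and the same center as $\Delta_W$. They tend to $0$ by \eqref{cfms}.

Since $U_0=mZ$, we may combine this with \eqref{repU} to get
\[
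\fint_Wf\,(k_Wm-1)Z=\int_{\delo}V\,(k_W-k)\,d\sigma .
\]
Let $G_j$ be the value of $G$ at the corkscrew point of $2^j\Delta_W$. By \eqref{V} and \eqref{GW},
\[
\fint_W|k_Wm-1|\lesssim\sum_{j\ge0}2^j\Big(\frac{G_0}{G_j}\Big)^\gamma\fint_{2^j\Delta_W}\Big|\frac k{k_W}-1\Big|\,d\sigma .
\]
By \eqref{cfms}, the $j$th term is at most $C2^j(G_0/G_j)^\gamma+C(G_0/G_j)^{\gamma-1}\lesssim2^{-j}$. By \eqref{jn}, each term tends to $0$ uniformly as $\ell(W)\to0$, and therefore so does the sum. Also $k_{W'}/k_W\to1$ for the cubes $W'$ that meet $4W$. Now \eqref{osc} with $c=1/k_W$ shows that $\varepsilon_W\to0$.\qed

\bigskip
\noindent{\it Proof of Theorem \ref{param}.} Let $A_0$ be flat, with Green function $w\approx\delta$ normalized so that $\omega_{A_0}=\sigma$. Put $E=(w/\delta)^2A_0$. Then $1/w$ satisfies \eqref{UE}, so $U_E=1/w$ and $\Pi(E)=A_0$. In view of \eqref{Pi}, the flat matrices are exactly the matrices $\Pi(E)$. The first assertion now follows from Theorem \ref{main}.

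The map $\Pi$ is Lipschitz in $L^\infty$ on matrices with a common ellipticity constant. To see this, apply Lemma \ref{stab} to $Z=U_E-U_{E'}$ and $H=\delta^2(E'-E)^T\nabla U_{E'}$. By \eqref{dg}, $H$ has size $C\|E-E'\|_\infty$ on every cube. So $\delta|Z|\lesssim\|E-E'\|_\infty$ by \eqref{schur}.

Now join $a\Pi(E)$ to $\Pi(E)$ by the path $(1-s+sa)\Pi(E)$, and join $\Pi(E)$ to $\Pi(E')$ by the path $\Pi((1-s)E+sE')$. Theorem \ref{main} bounds $[\omega]$ along both paths.\qed

\bigskip
\noindent{\it Proof of Theorem \ref{plane}.} By Theorem \ref{main} we need only identify the flat matrices. If $g\in W^{1,2}$ locally up to the boundary and $J=(-\partial_tg,\partial_xg)$, then
\begin{equation}\label{stream}
-\int_{\R^2_+}J\cdot\nabla\varphi=-\int_\R g(x,0)\,\partial_x\varphi(x,0)\,dx,\qquad\varphi\in\Lip .
\end{equation}

Suppose first that $A_0$ is given by the stated formula with $a=1$ and $f=(g,w)$. It is elliptic because $f$ is quasiconformal. We have
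\[
A_0^T\nabla w=(\det Df)(Df)^{-1}e_2=(-\partial_tg,\partial_xg),
\]
which is divergence free. Since $w>0$ in $\R^2_+$ and $w=0$ on the boundary, $w$ is the Green function at infinity. As $g(x,0)=x$, \eqref{stream} shows that $\omega_{A_0}=dx$.

Conversely, let $A_0$ be flat, with Green function $w$ normalized so that $\omega_{A_0}=dx$. Write the divergence free field $J=A_0^T\nabla w$ as $(-\partial_tg,\partial_xg)$. By \eqref{stream} we can choose $g$ with $g(x,0)=x$. The map $f=(g,w)$ satisfies $\det Df=J\cdot\nabla w\approx|Df|^2$. It is therefore quasiregular, and it extends to the plane by reflection.

Since $[Df]_W\lesssim1$, the extension has polynomial growth. By Stoilow's factorization \cite{AIM}, it is a polynomial composed with a quasiconformal map of the plane. The extension takes real values only on the real axis, where it is the identity. So the polynomial has degree one, and $f$ is a quasiconformal self-map of $\R^2_+$.

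The matrix $E=(\det Df)^{-1}Df\,A_0\,(Df)^T$ is elliptic, and
\[
E^Te_2=(\det Df)^{-1}(\nabla g\cdot J,\ \nabla w\cdot J)=(0,1).
\]
Thus the last row of $E$ is $(0,1)$, and $A_0$ has the stated form.\qed

\end{document}
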